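\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\ddb}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\dr}{\omega}
\newcommand{\e}{\epsilon}
\newcommand{\ka}{K\"{a}hler}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Complete \ka-Ricci flows]{Existence and uniqueness of complete K\"{a}hler-Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete \ka-Ricci flow on an arbitrary complex manifold is determined by its initial data, with no assumption on curvature, growth or a background metric. On a bounded pseudoconvex domain, complete flows correspond bijectively to closed positive $(1,1)$-currents with zero Lelong numbers. They all exist forever and converge after normalization to the complete \ka-Einstein metric. No other bounded domain carries a complete flow for all time.
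\end{abstract}

\maketitle

\section{Introduction}

On surfaces the Ricci flow is well posed without any condition at infinity. Giesen and Topping \cite{GT} constructed from every smooth metric a flow which is complete at all positive times, and Topping \cite{To} showed that there is only one. Topping and Yin \cite{TY1,TY2} extended both statements to nonatomic Radon measures. Peachey and Topping \cite{PT} proved that every complete flow comes from such a measure, and asked what replaces this correspondence in higher dimensions. We study their question for the \ka-Ricci flow
\begin{equation}\label{eq:krf}
\partial_t\dr=-\Ric(\dr).
\end{equation}

Bounded pseudoconvex domains are a natural setting, since by Cheng-Yau \cite{CY} and Mok-Yau \cite{MY} they are exactly the bounded domains with a complete \ka-Einstein metric of negative Ricci curvature. Ge, Lin and Shen \cite{GLS} constructed instantaneously complete flows on smooth strictly pseudoconvex domains, and on manifolds with a complete background metric of bounded geometry and uniformly negative Ricci curvature. Their initial metric is bounded together with all its derivatives. They left open the uniqueness of the flow, its maximality, and the removal of the background metric. Their hypotheses were weakened by Huang-Lee-Tam \cite{HLT} and Chau-Lee \cite{CL}. Recently Ganguly \cite{Ga} constructed complete flows on a class of relatively compact Stein domains which includes all bounded pseudoconvex domains. His initial data are currents with zero Lelong numbers and a global potential.

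Uniqueness in higher dimensions has so far needed extra hypotheses. These are curvature bounds along the flow in \cite{CZ,Lee2}, and completeness, a lower Ricci bound and a positive injectivity radius for the initial metric in \cite{HP2}. The closest result to ours is due to Huang and Peng \cite{HP1}. They assume that $\dr_0\le C\hat\dr$ for a complete metric $\hat\dr$ with Ricci curvature bounded below, and that $\dr_0-s\Ric(\hat\dr)+\ddb u\ge c\,\hat\dr$ for some $c>0$ and bounded $u$. They then prove uniqueness of instantaneously complete flows up to time $s$, also for Hermitian metrics which are \ka\ outside a compact set.

By a \emph{flow} we mean a smooth family of \ka\ forms solving \eqref{eq:krf} on a connected complex manifold of dimension $n$. It is \emph{complete} if each of its metrics is. If $\dr(t)$ converges in the sense of currents as $t\to0$, we call the limit the \emph{initial trace}. Our first theorem describes all complete flows on a bounded pseudoconvex domain.

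\begin{theorem}\label{thm:domain}
Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain, and let $S$ be a closed positive $(1,1)$-current on $\Omega$ with zero Lelong numbers, for instance any \ka\ metric. Then there is a unique complete flow $\dr(t)$ on $\Omega\times(0,\infty)$ with initial trace $S$. It is smooth up to $t=0$ on every open set where $S$ is a \ka\ form. As $t\to\infty$, $\dr(t)/t$ converges locally smoothly to the complete \ka-Einstein metric with $\Ric(\dr_{KE})=-\dr_{KE}$. Every complete flow on $\Omega\times(0,T)$ is the restriction of one of these flows.
\end{theorem}

When $S$ has a global potential, the existence statement is contained in \cite{Ga}. That hypothesis excludes, for example, many \ka\ metrics on a product of two annuli. The uniqueness and classification statements come from our main result, which holds on every complex manifold.

\begin{theorem}\label{thm:unique}
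Let $M$ be a complex manifold and let $\dr(t)$, $0<t<T$, be a complete flow on $M$.
\begin{enumerate}
\item[(i)] The initial trace exists, and it is a closed positive current with zero Lelong numbers.
\item[(ii)] Any complete flow with the same initial trace agrees with $\dr(t)$ as long as both are defined. In particular every \ka\ metric, complete or not, is the initial value of at most one instantaneously complete flow.
\item[(iii)] Suppose that $\dr(t)$ extends smoothly to a \ka\ metric at $t=0$. Then any flow $\dr'(t)$, $0\le t<T$, with $\dr'(0)=\dr(0)$, complete or not, satisfies
\[
\int_0^t\log\frac{\dr'(s)^n}{\dr(s)^n}\,ds\le0\quad\text{on }M\times[0,T).
\]
\end{enumerate}
\end{theorem}

Thus the \ka-Ricci flows of \cite{GLS,HLT,CL,Ga} are the only complete ones with their initial data. Part (iii) says that they are maximally stretched at the level of potentials. Finally, pseudoconvexity in Theorem \ref{thm:domain} cannot be dropped.

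\begin{theorem}\label{thm:converse}
A bounded domain in $\mathbb C^n$ which carries a complete flow for all $t\in(0,\infty)$ is pseudoconvex.
\end{theorem}

This was known for flows generated by Einstein metrics \cite{MY} and by expanding solitons \cite{Ga}.

The difficulty in Theorem \ref{thm:unique} is that, without a background metric, the only available cutoff functions come from the evolving distance, which may shrink arbitrarily fast. We average the competing potential in time, so that it becomes a subsolution of an \emph{elliptic} Monge-Amp\`ere equation. In comparing this subsolution with the complete flow, the time derivative of the cutoff is absorbed by the lower bound for the scalar curvature. For existence without a global potential we build a lower barrier from an average of Kiselman's Legendre transforms.

\section{The localized maximum principle and the parabolic Schwarz lemma}

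For $\dr=\sqrt{-1}g_{j\bar k}dz^j\wedge d\bar z^k$ we write $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$, $|\nabla u|^2=g^{j\bar k}u_ju_{\bar k}$, $R=\tr_\dr\Ric(\dr)$ and $\Box=\partial_t-\Delta$. The length of a curve is $\int(g_{j\bar k}\dot z^j\dot{\bar z}^k)^{1/2}$. After a constant rescaling of time, a flow is a Ricci flow and $\Box$ is a positive multiple of its heat operator. The first two statements are the localization method of Perelman \cite{Pe} and Chen \cite{Chen}; see also \cite{HP1}.

\begin{lemma}\label{lem:rho}
Let $\dr(t)$, $a\le t\le b$, be a complete flow on $M$. There is a continuous proper function $\rho:M\times[a,b]\to[0,\infty)$ with
\[
|\nabla\rho|\le1,\qquad\Box\rho\ge0
\]
in the following sense: at each point, $\rho$ is touched from above by a smooth function which satisfies these inequalities at that point.
\end{lemma}

\begin{proof}
Let $d$ be the distance at time $t$ from a fixed point $x_0$. Given $t_*$ and $L$, the metrics converge uniformly to $\dr(t_*)$ on the compact ball $\bar B_{t_*}(x_0,3L)$ as $t\to t_*$. Hence $\bar B_t(x_0,L)\subset B_{t_*}(x_0,2L)$ for $t$ near $t_*$, and $d$ is continuous and proper on $M\times[a,b]$. In particular the curvature is bounded on $\{d\le1\}$. By \cite[Lemma 8.3(a)]{Pe}, $\Box d$ is then bounded below on $\{d\ge1\}$, in the stated sense. Take $\rho=h(d)+\Lambda(t-a)$ with $\Lambda$ large, where $h$ is smooth, $h=0$ on $[0,2]$, $0\le h'\le1$, and $h'=1$ on $[3,\infty)$.
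\end{proof}

We will only maximize expressions which decrease when $\rho$ increases, so at a maximum point we may treat $\rho$ as smooth.

\begin{proposition}\label{prop:max}
Let $\dr(t)$, $0<t\le T$, be a complete flow, and let $A,B\ge0$ and $c>0$. If a smooth function $G$ satisfies
\[
\Box G\le-cG^2+A\sqrt G\,|\nabla G|\quad\text{wherever }G>B/t,
\]
then $G\le\max(B,1/c)/t$.
\end{proposition}

\begin{proof}
Take $\rho$ on $[a,T]$ with $a>0$, and set $\zeta=(1-\rho/L)_+$ and $H=(t-a)\zeta^2G$. Consider a positive maximum of $H$. If $G\le B/t$ there, then $H\le B$. Otherwise we use $\Box\zeta^2\le0$ and $\nabla G=-2G\nabla\zeta/\zeta$ to get
\[
0\le\frac{\Box H}{G}\le1-cH+\frac{2A\sqrt{TH}}{L}+\frac{8T}{L^2}.
\]
Let $L\to\infty$ and then $a\to0$.
\end{proof}

Since $\Box R=|\Ric|^2\ge R^2/n$, the choice $G=-R$ gives Chen's estimate for complete flows:
\begin{equation}\label{eq:R}
R\ge-n/t.
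\end{equation}

Let $\dr_E=\ddb|z|^2$. The first inequality below is a case of the parabolic Schwarz lemma in \cite{Lee1}. The other two adapt to the flow the completeness argument of Mok and Yau \cite{MY}.

\begin{proposition}\label{prop:schwarz}
There is $\beta=\beta(n)\in(0,1)$ with the following property. Let $D$ be a domain in the unit ball of $\mathbb C^n$, with Euclidean boundary distance $\delta_D$, and let $\dr(t)$, $0<t<T$, be a complete flow on $D$. Set $f=\log\det(g_{j\bar k})$ and $F=f-n\log t+n+1$. Then $F$ is nonincreasing in $t$, and
\begin{equation}\label{eq:three}
\dr(t)\ge t\dr_E,\qquad|\nabla\log F|^2\le\frac{8n}{t},\qquad F\ge\beta\log\frac1{\delta_D}.
\end{equation}
\end{proposition}

\begin{proof}
We have $\partial_tf=\Delta f=-R$, so the monotonicity is \eqref{eq:R}. The metric $\dr_B=-\ddb\log(1-|z|^2)\ge\dr_E$ has curvature $-(h_{i\bar j}h_{k\bar l}+h_{i\bar l}h_{k\bar j})$, where $h_{i\bar j}$ are its coefficients. The Chern-Lu formula therefore gives $\Box\tr_\dr\dr_B\le-(\tr_\dr\dr_B)^2$. By Proposition \ref{prop:max}, $\tr_\dr\dr_B\le1/t$. This proves the first inequality, and also $F\ge n+1$.

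Fix $t_0$ and put $s=t-t_0/2\in(0,t_0/2]$. On this interval $\tilde f=f-n\log t_0+n+1\ge1$ and $\Box\tilde f=0$. Let $u=\log\tilde f$ and $G=|\nabla u|^2$. Then $\Box u=G$ and $\Delta u=-R/\tilde f-G\le n/s-G$. Wherever $G>2n/s$, the Bochner formula along the flow gives
\[
\Box G\le-|\nabla\bar\nabla u|^2+2\sqrt G|\nabla G|\le-\frac{G^2}{4n}+2\sqrt G|\nabla G|.
\]
Hence $G\le4n/s$, which at $t=t_0$ is the second inequality.

The segment from $z\in D$ to a nearest boundary point has infinite length for $\dr(t)$. On its initial part of length $\sqrt t$ we have $F\le F(z)/\beta$, with $\beta=e^{-2\sqrt{8n}}$. The first inequality implies $\dr(t)\le te^F\dr_E$. So $\sqrt t\le\sqrt t\,e^{F(z)/2\beta}\delta_D(z)$, and the third inequality follows.
\end{proof}

Conversely, any metric satisfying \eqref{eq:three} is complete, because $\log F$ is then a Lipschitz exhaustion function. We also need a local upper barrier.

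\begin{lemma}\label{lem:barrier}
Let $V$ be a smooth, strictly plurisubharmonic solution of $\partial_tV=\log\det(V_{j\bar k})$ on $\{|z|\le1\}\times[0,\tau]$. Suppose that $V(\cdot,0)\le A+\nu\log(|z|^2+\e)$, where $0<\e\le1$ and $\nu\ge n\tau$. Then
\begin{equation}\label{eq:barrier}
V(0,\tau)\le A+(\nu-n\tau)\log\e+n\tau\log(5\nu).
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
W=A+(\nu-nt)\log(|z|^2+\e)-2nt\log(1-|z|^2)+nt\log(5\nu).
\]
The eigenvalues of $(W_{j\bar k})$ are at most
\[
\frac{\nu}{|z|^2+\e}+\frac{2\nu}{(1-|z|^2)^2}\le\frac{5\nu}{(|z|^2+\e)(1-|z|^2)^2}=e^{\partial_tW/n}.
\]
So for $\gamma>0$ the function $V-W-\gamma t$ has no maximum with $|z|<1$ and $t>0$. Its upper limit is nonpositive on the parabolic boundary. Hence $V\le W$.
\end{proof}

Taking $\e=1$, $\nu=n\tau$ and rescaling, we obtain for a solution on a closed ball $\bar B(z,r)$
\begin{equation}\label{eq:upper}
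V(z,t)\le\sup_{\bar B(z,r)}V(\cdot,0)+nt\log\frac{5nt}{r^2}.
\end{equation}

\section{\ka-Ricci flow on bounded pseudoconvex domains}

In this section we prove the existence and convergence statements of Theorem \ref{thm:domain}, and Theorem \ref{thm:converse}. After a dilation, $\Omega$ lies in the unit ball. Put $\delta=\delta_\Omega\le1$. By a partition of unity, $S=\alpha+\ddb\varphi_0$ with $\alpha$ smooth and closed. On any ball in $\Omega$ we can write $\alpha=\ddb q$, and $p=q+\varphi_0$ is plurisubharmonic. We will solve
\begin{equation}\label{eq:cma}
\partial_t\varphi=\log\frac{(\alpha+\ddb\varphi)^n}{\dr_E^n},\qquad\varphi(t)\to\varphi_0\quad\text{as }t\to0.
\end{equation}

Fix a smooth radial probability density $\chi$ supported in the unit ball. For $s<\log\delta(z)$ set
\[
P(z,s)=\int p(z+e^s\xi)\chi(\xi)\,d\xi-q(z).
\]
By the mean value property this does not depend on the choice of $q$. The function $P$ is smooth, and $P(z,\operatorname{Re}w)+q(z)$ is plurisubharmonic in $(z,w)$. It is convex and nondecreasing in $s$, and decreases to $\varphi_0$ as $s\to-\infty$. The vanishing of the Lelong numbers means that $P_s(z,s)\to0$ as $s\to-\infty$, for every $z$. The form $S_s=\alpha+\ddb P(\cdot,s)\ge0$ is the convolution of $S$ at scale $e^s$. We have
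\begin{equation}\label{eq:trace}
\tfrac14P_{ss}=P_{w\bar w}=e^{2s}\int p_{j\bar k}(z+e^w\xi)\,\xi^j\bar\xi^k\chi(\xi)\,d\xi\le e^{2s}\tr_{\dr_E}S_s,
\end{equation}
directly for smooth $p$, and by approximation in general.

Exhaust $\Omega$ by smooth strictly pseudoconvex domains $\Omega_j\Subset\Omega$. By \cite{CY}, $\Omega_j$ has a complete \ka-Einstein metric $\gamma_j=\ddb k_j$ of bounded geometry, where $\gamma_j^n=e^{k_j}\dr_E^n$. Proposition \ref{prop:schwarz}, applied to $t\gamma_j$, shows that $k_j\ge0$ and $k_j\to\infty$ at $\partial\Omega_j$. Choose $s_j\searrow-\infty$ with $e^{s_j}<\operatorname{dist}(\Omega_j,\partial\Omega)$, and $\e_j>0$ so small that $\e_jk_j\to0$ in $C^\infty_{loc}(\Omega)$. Put
\[
\varphi_j(0)=P(\cdot,s_j)+\e_jk_j\ge\varphi_0,\qquad\dr_j(0)=S_{s_j}+\e_j\gamma_j.
\]
The bounded geometry charts of $\gamma_j$ are bounded holomorphic maps from a fixed ball. By the Cauchy estimates, $S_{s_j}$ has bounded derivatives of all orders in these charts. So $\dr_j(0)$ is equivalent to $\gamma_j$ and has bounded geometry.

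We use the criterion of Lott and Zhang \cite[Theorem 4.1]{LZ}, in unnormalized form. A complete \ka\ metric $\eta$ of bounded geometry generates a flow for all time, with bounded curvature on compact time intervals, provided that for every $T$ there is a function $u$, bounded with all covariant derivatives, such that $\eta-T\Ric(\eta)+\ddb u$ is equivalent to $\eta$. For $\eta=\dr_j(0)$ we take $u=T\log(\gamma_j^n/\eta^n)$, which gives $\eta+T\gamma_j$. We obtain complete flows $\dr_j=\alpha+\ddb\varphi_j$ on $\Omega_j\times[0,\infty)$, with $\partial_t\varphi_j=f_j:=\log(\dr_j^n/\dr_E^n)$.

The main point is a lower bound for $\varphi_j$ which is locally finite for $t>0$. On compact manifolds, and for the Dirichlet problem, such bounds are due to \cite{GZ,DL,Do}. Here $S$ is uncontrolled near $\partial\Omega$, and we use instead Kiselman's attenuation of singularities \cite{Ki2}. For $a\le0$ and $t\ge0$ define
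\begin{gather*}
\psi_a(z,t)=\inf\{P(z,s)+\beta t(a-s):\ s<\min(a,\log\delta(z))\},\\
\Psi(z,t)=\int_{-\infty}^0\psi_a(z,t)e^a\,da.
\end{gather*}
Since $-\log\delta$ is plurisubharmonic, the set $\{\operatorname{Re}w<\min(a,\log\delta(z))\}$ is pseudoconvex. Kiselman's minimum principle \cite{Ki1} then says that $\psi_a(\cdot,t)+q$ is plurisubharmonic. The $\psi_a$ are upper semicontinuous in $(z,t)$ and locally bounded above uniformly in $a$, so $\Psi$ has the same two properties. Also $\Psi$ is nondecreasing in $t$, and $\Psi(\cdot,0)=\varphi_0$.

\begin{lemma}\label{lem:C0}
For every $t>0$ the function $\Psi(\cdot,t)$ is locally bounded. There is $C=C(n)$ such that
\[
\varphi_j\ge\Psi+nt\log t-Ct\quad\text{on }\Omega_j\times[0,\infty).
\]
\end{lemma}

\begin{proof}
For $t>0$ let
\[
\sigma(z,t)=\sup\{s<\log\delta(z):P_s(z,s)<\beta t\}\in(-\infty,0].
\]
It is nondecreasing and left continuous in $t$. By convexity, the infimum defining $\psi_a$ is attained or approached at $s=\min(a,\sigma)$. Hence
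\begin{equation}\label{eq:Psit}
\Psi(z,t)-\Psi(z,t')\le\beta(t-t')|\sigma(z,t')|\quad\text{for }0<t'<t.
\end{equation}
If $b<\sigma(z_0,t)$, then $P_s(z,b)<\beta t$ for all $z$ near $z_0$. For these $z$,
\begin{equation}\label{eq:local}
\psi_a(z,t)=P(z,a)\quad\text{for all }a\le b.
\end{equation}
Moreover $\psi_a(z,t)\ge P(z,b)-\beta t(b-a)_+$ for all $a$. This proves the local boundedness.

Let $Z=\varphi_j-\Psi-nt\log t+Ct$ on $\Omega_j\times[0,T]$. This function is lower semicontinuous and is nonnegative at $t=0$. It tends to $+\infty$ at $\partial\Omega_j$ uniformly in $t$, because $k_j\to\infty$ and $f_j\ge n\log t$. If $Z$ is somewhere negative, it has a minimum at a point $(z_0,t)$ with $t>0$. Write $\sigma=\sigma(z_0,t)$. At this point \eqref{eq:Psit} gives
\begin{equation}\label{eq:contra}
f_j\le n\log t+\beta|\sigma|+n-C.
\end{equation}

Suppose first that $\sigma=\log\delta(z_0)$. Since $\delta_{\Omega_j}\le\delta$, \eqref{eq:three} gives $f_j\ge n\log t+\beta|\sigma|-n-1$.

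Suppose next that $\sigma<\log\delta(z_0)$, so that $P_s(z_0,\sigma)=\beta t$. Take $b'<b<\sigma$ and put $m=e^b-e^{b'}$. By \eqref{eq:local}, near $z_0$ we have
\[
\Psi(\cdot,t)=\int_{b'}^bP(\cdot,a)e^a\,da-(1-m)q+(\text{a plurisubharmonic function}).
\]
A smooth function touching a plurisubharmonic function from above has nonnegative complex Hessian at the point of contact. Therefore $\dr_j\ge\int_{b'}^bS_ae^a\,da$ at $(z_0,t)$. By \eqref{eq:trace},
\[
\tr_{\dr_E}\dr_j\ge\frac14\int_{b'}^be^{-a}P_{ss}(z_0,a)\,da\ge\frac{e^{-b}}4\big(P_s(z_0,b)-P_s(z_0,b')\big).
\]
Letting $b'\to-\infty$ and $b\to\sigma$, we see that one eigenvalue of $\dr_j$ is at least $\beta te^{|\sigma|}/4n$. The others are at least $t$, by \eqref{eq:three}. So $f_j\ge n\log t+|\sigma|-\log(4n/\beta)$.

In both cases \eqref{eq:contra} fails for $C=2n+2+\log(4n/\beta)$.
\end{proof}

\begin{proposition}\label{prop:exist}
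There is a complete flow on $\Omega\times(0,\infty)$ with initial trace $S$. It is smooth up to $t=0$ on every open set where $S$ is a \ka\ form.
\end{proposition}

\begin{proof}
Lemma \ref{lem:C0}, together with \eqref{eq:upper} for $V=q+\varphi_j$, bounds $\varphi_j$ on compact subsets of $\Omega\times(0,\infty)$ uniformly for large $j$. Since $f_j-n\log t$ is nonincreasing,
\[
f_j(t)\le\frac2t\big(\varphi_j(t)-\varphi_j(t/2)\big)+n\log2.
\]
As $\dr_j\ge t\dr_E$, the metrics $\dr_j$ are therefore uniformly equivalent to $\dr_E$ on such compact sets. For \eqref{eq:krf}, uniform equivalence implies interior bounds for all derivatives \cite{SW}. So a subsequence of $\varphi_j$ converges locally smoothly to a solution $\varphi$ of the equation in \eqref{eq:cma}. The flow $\dr=\alpha+\ddb\varphi$ inherits \eqref{eq:three} with $D=\Omega$, and hence is complete.

For $\bar B(z,r)\subset\Omega$ the two bounds on $\varphi_j$ give
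\[
\varphi_0(z)+nt\log t-Ct\le\varphi(z,t)\le\sup_{\bar B(z,r)}p-q(z)+nt\log\frac{5nt}{r^2}.
\]
Since $p$ is upper semicontinuous, $\varphi(t)\to\varphi_0$ pointwise. By dominated convergence this also holds in $L^1_{loc}$. Thus the initial trace is $S$.

If $S$ is a \ka\ form on an open set $U$, then $\dr_j(0)\to S$ in $C^\infty_{loc}(U)$. We use Lu's form \cite[Theorem 1.2]{Lu} of Perelman's pseudolocality theorem. It states that if a complete Ricci flow of bounded curvature has $|Rm|\le r^{-2}$ on $B_0(x,r)$ at time $0$, and this ball has volume at least $v_0r^{2n}$, then $|Rm|\le(\e r)^{-2}$ on $B_t(x,\e r)$ for $t\le(\e r)^2$, where $\e=\e(n,v_0)$. Together with Shi's local estimates with initial derivative bounds \cite[Theorem 14.16]{Chow}, this bounds all derivatives of $\dr_j$ near each point of $U\times\{0\}$, uniformly in $j$. The bounds pass to the limit.
\end{proof}

It remains to study large times. The next proposition proves both the convergence in Theorem \ref{thm:domain} and Theorem \ref{thm:converse}.

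\begin{proposition}\label{prop:limit}
Let $\dr(t)$, $0<t<\infty$, be a complete flow on a bounded domain $D\subset\mathbb C^n$. Then $D$ is pseudoconvex, and $\dr(t)/t$ converges in $C^\infty_{loc}$ to the complete \ka-Einstein metric of $D$.
\end{proposition}

\begin{proof}
We may assume that $D$ lies in the unit ball. By Proposition \ref{prop:schwarz}, $f-n\log t$ decreases to a function $k\ge0$, and $\dr_E\le\dr(t)/t\le e^{f(1)}\dr_E$ for $t\ge1$. The estimates of \cite{SW}, applied to the flows $\lambda^{-1}\dr(\lambda t)$, bound $\dr(t)/t$ in $C^\infty_{loc}$ for $t\ge2$. So $f-n\log t\to k$ in $C^\infty_{loc}$, and
\[
\frac{\dr(t)}t=\frac{\dr(1)}t+\ddb\Big(\frac1t\int_1^t(f-n\log s)\,ds\Big)\longrightarrow\dr_\infty:=\ddb k.
\]
We have $\dr_\infty\ge\dr_E$ and $\dr_\infty^n=e^k\dr_E^n$, so $\Ric(\dr_\infty)=-\dr_\infty$. In the limit, \eqref{eq:three} gives
\[
k+n+1\ge\beta\log\frac1{\delta_D},\qquad|\nabla\log(k+n+1)|^2_{\dr_\infty}\le8n.
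\]
Hence $k$ is a plurisubharmonic exhaustion of $D$, and $\dr_\infty$ is complete. There is only one complete metric with $\Ric(\dr)=-\dr$, by \cite{CY}.
\end{proof}

In particular the normalized flow $e^{-t}\dr(e^t-1)$ converges to $\dr_{KE}$. The remaining assertions of Theorem \ref{thm:domain} follow from Proposition \ref{prop:exist} and Theorem \ref{thm:unique}(i),(ii), which we now prove.

\section{\ka-Ricci flow on general manifolds without a background metric}

Fix a smooth volume form $\mu$ on $M$, and let $\theta=\ddb\log\mu$. A \emph{potential} of a flow is a smooth function $\varphi$ such that
\begin{equation}\label{eq:pot}
\dr(t)=\alpha+t\theta+\ddb\varphi,\qquad\dot\varphi=\log\frac{\dr(t)^n}{\mu},
\end{equation}
for some smooth closed form $\alpha$ independent of $t$. Any time primitive of $\log(\dr^n/\mu)$ is a potential, and $\ddot\varphi=-R$. By shrinking $T$ we may assume that our flows are defined at $t=T<\infty$.

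We begin with the initial trace. The concavity in time used here is familiar from \cite{PT,DGL}.

\begin{lemma}\label{lem:trace}
Let $\varphi$ be a potential of a complete flow on $M\times(0,T]$. As $t\to0$, $\varphi(t)$ converges pointwise and in $L^1_{loc}$ to a quasi-plurisubharmonic function $\varphi_0$. The current $\alpha+\ddb\varphi_0$ is positive and has zero Lelong numbers. Moreover
\begin{gather}
\limsup_{(y,t)\to(x,0)}\varphi(y,t)\le\varphi_0(x),\label{eq:usc}\\
\varphi(t)\ge\Big(1-\frac tT\Big)\varphi_0+\frac tT\varphi(T)-nt\log\frac Tt.\label{eq:concave}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:R}, $\varphi-nt\log t$ is concave in $t$. This gives a pointwise limit $\varphi_0$ with values in $[-\infty,\infty)$, and it gives \eqref{eq:concave}.

Work on a closed unit coordinate ball centered at $x$. Adding to $\varphi$ a local potential of $\alpha$ and $t\log(\mu/\dr_E^n)$, we get a strictly plurisubharmonic solution $V$ of $\partial_tV=\log\det(V_{j\bar k})$. By concavity, $V-nt\log t+Ct$ is increasing in $t$ on this ball when $C$ is large. This gives \eqref{eq:usc}. It also shows that the limit $p$ of $V$ is plurisubharmonic or identically $-\infty$.

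Suppose that $p\equiv-\infty$, or that $p$ has a positive Lelong number at the center. Then $p\le A-1+\nu\log|z|^2$ for some $A$ and some $\nu>0$. Fix $\tau=\min(T/2,\nu/2n)$. For each $\e\in(0,1]$, \eqref{eq:usc} gives $V(\cdot,a)\le A+\nu\log(|z|^2+\e)$ for all small $a>0$. Apply \eqref{eq:barrier} from time $a$, and let $a\to0$ and then $\e\to0$. We get $V(0,\tau)=-\infty$, which is absurd. So $p$ is plurisubharmonic with zero Lelong number at $x$, and the convergence in $L^1_{loc}$ follows by monotonicity.
\end{proof}

This proves Theorem \ref{thm:unique}(i). The key to uniqueness is the following estimate, which says that data far away have little influence on a complete flow.

\begin{proposition}\label{prop:key}
Let $\dr(t)$, $0\le t\le T$, be a complete flow on $M$. For every $x_0\in M$ and $\e>0$ there is a compact set $K\subset M$ with the following property. If $u\in C^\infty(M\times[0,T])$ satisfies
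\begin{equation}\label{eq:sub}
\dr+\ddb u>0,\qquad\dot u\le\log\frac{(\dr+\ddb u)^n}{\dr^n},
\end{equation}
and $u(\cdot,0)\le0$ on $K$, then $u(x_0,t)\le\e$ for all $t\in[0,T]$.
\end{proposition}

\begin{proof}
Write $\dr_0=\dr(0)$, and let $\psi$ be the potential with $\psi(0)=0$. Thus $\dr=\dr_0+t\theta+\ddb\psi$. As in \cite{TZ}, consider
\[
v=\psi-t\dot\psi+nt.
\]
We have $v(0)=0$ and $\dot v=n+tR\ge0$. Taking traces gives $\Delta v=n+tR-\tr_\dr\dr_0$. Hence
\begin{equation}\label{eq:v}
v\ge0,\qquad\dot v\ge0,\qquad\Box v=\tr_\dr\dr_0>0,\qquad\partial_t\frac\psi t=\frac nt-\frac v{t^2}.
\end{equation}
Integrating the last identity, we get for $0<s\le t$
\begin{equation}\label{eq:chord}
-ns\log\frac ts\le\psi(s)-\frac st\psi(t)\le\Big(1-\frac st\Big)v(t).
\end{equation}
Let $\rho$ be given by Lemma \ref{lem:rho}. Let $K_L\subset M$ be the projection of the compact set $\{\rho\le L\}$.

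\medskip\noindent\emph{Step 1: elliptic subsolutions.} Let $L^2\ge2T$ and $0<\tau\le T$. Suppose that $\Phi\in C^\infty(M)$ satisfies
\begin{equation}\label{eq:ell}
\eta:=\dr_0+\tau\theta+\ddb\Phi>0,\qquad\eta^n\ge e^{\Phi/\tau}\mu\quad\text{on }K_L.
\end{equation}
We claim that
\begin{equation}\label{eq:step1}
\Phi\le\psi(\tau)+4n\tau\quad\text{on }\{\rho(\cdot,\tau)\le L/2\}.
\end{equation}
Put $G(r)=-2n\log(1-r/L)$, so that $G'>0$ and $G''=2nL^{-2}e^{G/n}$. On the set $\{(x,s):0<s\le\tau,\ \rho(x,s)<L\}$ consider
\[
Q=\frac\Phi\tau-\frac{\psi}s-G(\rho)-n\log\frac\tau s.
\]
Since $\psi/s$ is bounded on $K_L\times(0,\tau]$, $Q$ tends to $-\infty$ as $s\to0$ or $\rho\to L$. So $Q$ attains a maximum. At the maximum point $\partial_sQ\ge0$, which by \eqref{eq:v} means $G'\partial_s\rho\le v/s^2$. Since $\Box\rho\ge0$ and $|\nabla\rho|\le1$, we obtain
\[
\Delta G(\rho)\le G'\partial_s\rho+G''\le\frac v{s^2}+G''.
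\]
At the same point $\ddb Q\le0$, that is,
\[
\frac\eta\tau+\Big(\frac1s-\frac1\tau\Big)\dr_0\le\frac{\dr(s)}s+\ddb G(\rho).
\]
Drop the term with $\dr_0$, take the trace with respect to $\dr(s)$, and use the arithmetic-geometric mean inequality. This gives
\begin{align*}
\log\frac{\eta^n}{\dr(s)^n}&\le n\log\frac\tau s+n\log\Big(1+\frac v{ns}+\frac{sG''}n\Big)\\
&\le n\log\frac\tau s+\frac vs+n\log\Big(1+\frac{sG''}n\Big)\\
&\le n\log\frac\tau s+\frac vs+G+n\log2.
\end{align*}
On the other hand, \eqref{eq:ell} gives
\[
\frac\Phi\tau\le\dot\psi+\log\frac{\eta^n}{\dr(s)^n}=\frac\psi s-\frac vs+n+\log\frac{\eta^n}{\dr(s)^n}.
\]
The terms $v/s$ cancel, so $\max Q\le n+n\log2$. Taking $s=\tau$ and using $G(L/2)=2n\log2$, we get \eqref{eq:step1}.

\medskip\noindent\emph{Step 2: averaging in time.} Let $\lambda\in(0,1/2]$ and $L'>0$. Choose $L\ge\sqrt{2T}$ so large that $\rho\le L/2$ on $K_{L'}\times[0,T]$; then $K_{L'}\subset K_L$. We claim that if $u$ satisfies \eqref{eq:sub} and $u(\cdot,0)\le0$ on $K_L$, then
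\begin{equation}\label{eq:step2}
u\le2\lambda v+C_\lambda\quad\text{on }K_{L'}\times[0,T],\qquad C_\lambda=1+2nT\Big(5+\log\frac1\lambda\Big).
\end{equation}
Choose a smooth convex function $h$ with $h=0$ on $(-\infty,0]$, $0\le h'\le1$ and $h(r)\ge r-1$. Put $w=h(u)\ge0$. Then
\[
\dr':=\dr+\ddb w\ge(1-h')\dr+h'(\dr+\ddb u),
\]
so $w$ also satisfies \eqref{eq:sub}, by the concavity of $\log\det$. Thus $\phi=\psi+w$ satisfies $\dot\phi\le\log(\dr'^n/\mu)$, and $\phi(0)=0$ on $K_L$.

Fix $t\in(0,T]$ and define $b>0$ by $e^{-bt}=1-\lambda$. Let $m$ be the probability measure on $[0,t]$ given by $be^{-bs}ds$ plus a mass $1-\lambda$ at $s=t$. Integration by parts gives
\[
\int\phi\,dm=\phi(0)+\int_0^t\dot\phi\,e^{-bs}ds,\qquad\tau:=\int s\,dm=\int_0^te^{-bs}ds=\frac\lambda b.
\]
Note that $(1-\lambda)t\le\tau\le t$. Set $\Phi=\int\phi\,dm+n\tau\log\lambda$. Then
\[
\eta=\dr_0+\tau\theta+\ddb\Phi=\int\dr'\,dm\ge\lambda\int_0^t\dr'(s)\,\frac{e^{-bs}ds}\tau.
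\]
The last integral is an average. By the concavity of $\log\det$, on $K_L$ we have
\[
\log\frac{\eta^n}\mu\ge n\log\lambda+\frac1\tau\int_0^t\dot\phi\,e^{-bs}ds=\frac\Phi\tau.
\]
So Step 1 applies. Since $w\ge0$, on $K_{L'}$ it yields
\[
(1-\lambda)w(t)\le\int w\,dm\le\psi(\tau)-\int\psi\,dm+nt\Big(4+\log\frac1\lambda\Big).
\]
By \eqref{eq:chord}, $\psi(\tau)\le\frac\tau t\psi(t)+\lambda v(t)$ and $\int\psi\,dm\ge\frac\tau t\psi(t)-nt$. As $u\le w+1$, this proves \eqref{eq:step2}.

\medskip\noindent\emph{Step 3: the linear maximum principle.} From \eqref{eq:sub} we have $\dot u\le\Delta u$. By \eqref{eq:v}, the function
\[
Z=u-2\lambda v-\frac{C_\lambda}{L'}\rho
\]
satisfies $\Box Z<0$. On the compact set $\{\rho\le L'\}$ we have $Z\le0$ where $t=0$, and also where $\rho=L'$, by \eqref{eq:step2}. Hence $Z\le0$ on this set. If $L'>\max_t\rho(x_0,t)$, we conclude that
\[
u(x_0,t)\le2\lambda v(x_0,T)+\frac{C_\lambda}{L'}\max_t\rho(x_0,t).
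\]
The constant $C_\lambda$ does not depend on $L'$. Choose first $\lambda$ small and then $L'$ large, so that the right side is at most $\e$, and take $K=K_L$.
\end{proof}

The last step parallels the end of the argument in \cite{HP1}, where the reference metric is used to bound the potentials. We now allow the initial data to be incomplete or singular. The convex combination below is of the kind used in \cite{GZ}.

\begin{proposition}\label{prop:compare}
Let $\dr(t)$ be a complete flow on $M\times(0,T]$, with potential $\varphi$ and limit $\varphi_0$ as in Lemma \ref{lem:trace}. Let $\dr'(t)$ be any flow on $M\times(0,T]$ which has a potential $\varphi'$ with the same form $\alpha$. If
\[
\limsup_{(y,t)\to(x,0)}\varphi'(y,t)\le\varphi_0(x)\quad\text{for all }x\in M,
\]
then $\varphi'\le\varphi$.
\end{proposition}

\begin{proof}
Fix $t_0\in(0,T)$. For $0<a<t_0$ put $\kappa=(t_0-a)/(T-a)$. For $t\in[t_0,T]$ define $t'\in[a,T]$ by $t=(1-\kappa)t'+\kappa T$, and set
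\[
\phi_a(t)=(1-\kappa)\varphi'(t')+\kappa\varphi(T)+nt\log(1-\kappa)-nt_0\log\frac T{t_0}-t_0.
\]
Then
\[
\alpha+t\theta+\ddb\phi_a=(1-\kappa)\dr'(t')+\kappa\dr(T),\qquad\dot\phi_a=\log\frac{\big((1-\kappa)\dr'(t')\big)^n}\mu.
\]
Hence $u_a=\phi_a-\varphi$ satisfies \eqref{eq:sub} on $[t_0,T]$, where $\dr(t)$ is complete.

At $t=t_0$ we have $t'=a$, and $\kappa\to t_0/T$ as $a\to0$. By the hypothesis and \eqref{eq:concave},
\[
\limsup_{(y,a)\to(x,0)}u_a(y,t_0)\le-t_0<0\quad\text{for all }x\in M.
\]
So on any given compact set, $u_a(\cdot,t_0)\le0$ for all small $a$. Proposition \ref{prop:key} now gives $\limsup_{a\to0}\phi_a(x,t)\le\varphi(x,t)$ for all $x\in M$ and $t\in(t_0,T]$. Letting $t_0\to0$, we obtain $\varphi'(x,t)\le\varphi(x,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Part (i) is Lemma \ref{lem:trace}.

For (ii), let $\dr$ and $\dr'$ be complete flows with the same initial trace. Choose potentials $\varphi,\varphi'$, with forms $\alpha,\alpha'$ and limits $\varphi_0,\varphi_0'$. Then $\alpha+\ddb\varphi_0=\alpha'+\ddb\varphi_0'$. By elliptic regularity, $\varphi_0=\varphi_0'+h$ almost everywhere for a smooth function $h$. Both sides are quasi-plurisubharmonic, so this holds everywhere. After replacing $\varphi'$ by $\varphi'+h$, we have $\alpha'=\alpha$ and $\varphi_0'=\varphi_0$. Both potentials satisfy \eqref{eq:usc}, so Proposition \ref{prop:compare} applies in both directions. Thus $\varphi=\varphi'$ and $\dr=\dr'$.

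For (iii), apply Proposition \ref{prop:compare} with $\alpha=\dr(0)$ to the two potentials which vanish at $t=0$.
\end{proof}

This also completes the proof of Theorem \ref{thm:domain}.

\section{Further discussions}

Theorem \ref{thm:unique} shows that a complete flow inherits every holomorphic symmetry of its initial trace. More generally, let $\dr(t)$ be a complete flow on $(0,\infty)$ with trace $S$, and let $\Theta$ be a biholomorphism with $\Theta^*S=\lambda S$ for some $\lambda>0$. Then $\Theta^*\dr(t)=\lambda\dr(t/\lambda)$, since both sides are complete flows with the same trace. In particular, an expanding \ka-Ricci soliton with complete metric and complete vector field is determined, as a flow, by its initial current.

We have not settled existence beyond bounded domains. On manifolds with a complete background metric, as in \cite[Theorem 1.2]{GLS}, we add uniqueness and maximality but no new existence result. The natural remaining question is whether Theorem \ref{thm:domain} holds on every Stein manifold which carries a possibly incomplete \ka\ metric with $\Ric\le-1$. Some such hypothesis is needed for long time existence, since a metric of finite area on $\mathbb C$ becomes extinct in finite time \cite{GT}. Our proof uses bounded coordinates for the Schwarz lemma, and to make $\log\det(g_{j\bar k})$ a solution of the heat equation which is bounded below at positive times. We do not know how to prove completeness without them.

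Finally, Theorem \ref{thm:unique}(iii) compares time integrals of logarithms of volume forms. On surfaces the metrics themselves are ordered \cite{GT}, and we make no such claim for $n\ge2$. Our argument also does not decide whether a complete Riemannian Ricci flow starting from a \ka\ metric must remain \ka.

\end{document}
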